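\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\rset}{\mathbb{R}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\un}{\mathrm{u}}
\newcommand{\st}{\mathrm{s}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Fermi acceleration of typical orbits]{FERMI ACCELERATION OF TYPICAL ORBITS DERIVED FROM DRIVEN GEODESIC DYNAMICS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Fermi acceleration; Mather's problem; Anosov flow; adiabatic invariant; Kolmogorov equation; Bessel process.}

\subjclass[2020]{37J40, 37D40, 70H11, 60F05.}

\begin{abstract}
A particle on a closed negatively curved manifold of dimension $d\ge2$ is driven periodically in time through the potential, the vector potential or the metric. Let $m=5,3,1$ in these three cases. If $d\le m$, almost every orbit is recurrent. If $d>m$ and the driving is non-degenerate, the orbits whose energy tends to infinity have infinite measure and full density at high energy. Almost all of them have energy $t^{2/m+o(1)}$, and their rescaled speed has an explicit limit law of gamma type. In particular, in Mather's acceleration problem on such a manifold the accelerated orbits have positive measure exactly when $d\ge6$. The system is fixed and deterministic, with no small parameter.
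\end{abstract}

\maketitle

\section{Introduction to Fermi Acceleration}\label{intro}

A particle that moves on a closed connected manifold $\Sigma$ of dimension $d\ge 2$, under forces that vary periodically in time, is described by the Hamiltonian system
\begin{equation}\label{ham}
\dot q=\partial_pH,\qquad \dot p=-\partial_qH,\qquad
H(t,q,p)=\tfrac12|p-A_t(q)|_{g_t}^2+V_t(q).
\end{equation}
The metric $g_t$, the one-form $A_t$ and the potential $V_t$ are smooth and have period one in $t$. The flow exists for all times, since $|dH/dt|\le C(1+|H|)$, and it preserves the Liouville measure $\mu$ on $T^*\Sigma$. We write $z_t=(q(t),p(t))$ for the orbit with $z_0=z$. The energy is not conserved, and the object of study is the set of {\it accelerated} initial data
\[
\mathcal E:=\{z\in T^*\Sigma:\ |p(t)|\to\infty \mbox{ as } t\to+\infty\}.
\]
Throughout, the geodesic flow of every $g_t$ is assumed to be Anosov, as it is in negative curvature.

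The question whether oscillating forces can give a particle unbounded energy goes back to Fermi \cite{fermi}. Mather found orbits of unbounded energy for a generic metric and a generic periodic potential on the two-torus. Proofs and extensions are given in Refs. \cite{BT,DLS,GT,GL}. These works construct special orbits that follow chains of hyperbolic trajectories, and they do not determine the measure of $\mathcal E$.

For typical orbits the physics literature predicts that the energy diffuses when the frozen system is chaotic \cite{ott,wilkinson,jarzynski}. For billiards with moving walls this leads to a universal velocity distribution \cite{JS}, and to the conjecture that chaos of the frozen system suffices for acceleration \cite{LRA}. Ref. \cite{dolg_fermi} surveys the mathematical problems. To our knowledge it has remained open, for Mather's problem and its variants \eqref{ham}, whether $\mathcal E$ has positive measure and how fast a typical orbit gains energy.

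This work answers both questions in the Anosov case. The answer depends on the highest order term of $H$ that is driven:
\[
\begin{array}{l|c|c|c}
\mbox{driven term} & m & \mu(\mathcal E)>0 \mbox{ if and only if} & \mbox{energy a.e. on }\mathcal E\\ \hline
\mbox{potential } V_t & 5 & d\ge6 & t^{2/5+o(1)}\\
\mbox{one-form } A_t & 3 & d\ge4 & t^{2/3+o(1)}\\
\mbox{metric } g_t & 1 & d\ge2 & t^{2+o(1)}
\end{array}
\]
Theorem \ref{thm} treats the accelerated case and gives the limit law, and Theorem \ref{rec_thm} proves recurrence in the remaining dimensions. The only further assumption is that a Green--Kubo coefficient is not zero. For a driven potential in negative curvature, this excludes just the potentials $V'(q)+V''(t)$, for which the motion is autonomous.

The method comes from Szepessy's derivation of Langevin dynamics from Ehrenfest dynamics \cite{szepessy}. There the Hamiltonian system, with random initial data, is compared with a diffusion by evaluating the residual of the Kolmogorov backward equation along the Hamiltonian orbits, and the diffusion coefficient is identified from the separation of two time scales. Here the geodesic motion takes the place of the heat bath, and the speed of the particle takes the place of the large mass parameter. The residual is estimated in Ref. \cite{szepessy} by the first variation of the flow. That variation grows exponentially for chaotic motion, so we use correctors in the manner of Ref. \cite{PSV} instead.

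The closest rigorous result known to us is that of Chernov and Dolgopyat \cite{galton}, who prove a Bessel type limit and recurrence for the Galton board, an autonomous planar billiard in a constant field. The exponents $2/3$ and $2/5$ and the two dimension thresholds are familiar from random media. Ref. \cite{DK} proves the $t^{2/3}$ law in a random force field for $d\ge4$, Ref. \cite{ADLP} obtains both exponents from a random walk model, and Ref. \cite{SD} proves the $t^{2/5}$ law for a Markov chain model when $d>5$. Exponential acceleration of typical orbits is known for a billiard with switching walls \cite{KZ}, where the mechanism is different. Diffusion limits for hyperbolic fast--slow systems are proved in Refs. \cite{dolg_av,DL,DLPV}, and a Hamiltonian version is sketched in Ref. \cite{mackay}. They concern a finite time range as a parameter tends to zero, whereas membership of $\mathcal E$ depends on the entire future of one system.

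Three points make it possible to reach infinite time:
\begin{itemize}
\item The Kolmogorov residual is bounded relative to the mass that is present, up to an arbitrary negative power of the speed.
\item A moving absorbing barrier removes the orbits that approach low energy, where nothing is known about the dynamics, and makes the remainder integrable in time.
\item The invariance of $\mu$, applied at the last passage of an energy level, turns polynomial error bounds into statements about almost every orbit.
\end{itemize}
The other tools are borrowed. Regularity of the density along unstable directions is the idea behind Dolgopyat's standard pairs \cite{dolg_av}. We use it in the microlocal form of Refs. \cite{BaT,FS,DZ}, with parameters as in Ref. \cite{bonthonneau}. The test functions for recurrence and transience are of Lamperti's type \cite{lamperti}.

Section \ref{formal} introduces the adiabatic invariant and derives the diffusion formally. Section \ref{results} specifies the data and states the two theorems, which are proved in Section \ref{estimates}.

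\section{The Adiabatic Invariant and Derivation of Energy Diffusion}\label{formal}

Write $H=h_2+h_1+h_0$, with $h_j$ homogeneous of degree $j$ in $p$. Let $k=2$ if $g_t$ depends on $t$, let $k=1$ if $g_t$ is constant but $A_t$ is not, and let $k=0$ otherwise. Then $\partial_tH$ has degree at most $k$ in $p$. Define
\[
m:=5-2k,\qquad \ell_t:=\operatorname{Vol}(\Sigma,g_t)^{1/d}.
\]

\subsection{Slow and fast variables}
Let $\omega_d$ be the volume of the unit ball in $\rset^d$. The {\it adiabatic invariant} is
\[
x(t,z):=\big(\omega_d^{-1}\mu\{z':H(t,z')\le H(t,z)\}\big)^{1/d}=\ell_t|p|_{g_t}+\mathcal O(1).
\]
Let $S$ be the compact connected manifold of rays in $T^*\Sigma$, and let $\theta\in S$ be the ray through $z$. Division of $p$ by $\varrho$ turns the level set $H=\varrho^2/2$ into
\[
h_2+\varrho^{-1}h_1+\varrho^{-2}h_0=1/2 .
\]
For $1/\varrho$ near zero this is a graph over $S$, smooth in $(t,1/\varrho)$. The Hamiltonian vector field of $H(t,\cdot)$ is $\varrho$ times that of the rescaled Hamiltonian, and $x/\varrho$ is a smooth positive function of $(t,1/\varrho)$. Hence $(t,x,\theta)$ are coordinates for large $x$, and in these coordinates the derivative along \eqref{ham} is
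\begin{equation}\label{Y}
Y=xX+W,\qquad W=\partial_t+x^{k-1}f\,\partial_x .
\end{equation}
Here $xX$ is the frozen Hamiltonian field and $W$ is the time derivative at fixed $(q,p)$. Both preserve $d\mu\,dt$. The vector field $X$ on $S$ and the function $f$ depend smoothly on the parameter
\[
\pi=(t,\varepsilon)\in(\rset/\mathbb Z)\times(-\varepsilon_0,\varepsilon_0),\qquad \varepsilon=1/x.
\]
At $\varepsilon=0$ the field $\ell_tX$ generates the unit speed geodesic flow of $g_t$. For small $\varepsilon_0$ the flow $\varphi_\tau$ of $X$ is therefore Anosov. It preserves a smooth probability measure $\mu_\pi$, with $d\mu=\omega_d\,d(x^d)\,d\mu_\pi$, and so it is ergodic \cite{anosov}. We denote the mean with respect to $\mu_\pi$ by $\Pi$.

The volume $\mathcal V(t,E)=\mu\{H(t,\cdot)\le E\}$ satisfies $\partial_t\mathcal V=-\partial_E\mathcal V\;\Pi\partial_tH$. Consequently $\dot x=x(\partial_tH-\Pi\partial_tH)\,\partial_E\mathcal V/(d\,\mathcal V)$. This gives the form of $W$ in \eqref{Y}, with
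\begin{equation}\label{f}
\Pi f=0,\qquad f|_{\varepsilon=0}=\ell_t^{2-k}\psi_t ,
\end{equation}
where $\psi_t$ is the restriction of $\partial_th_k$ to the unit cotangent bundle of $g_t$, minus its mean. Since $k\le2$, there is a constant $C_*$ such that
\begin{equation}\label{speed}
|d\log x/dt|\le C_*\quad\mbox{for large }x.
\end{equation}
Integration by parts against functions of $(t,x)$ shows that
\begin{equation}\label{div}
\Pi Wv=x^{1-d}\partial_x\big(x^{d+k-2}\,\Pi(fv)\big)\quad\mbox{if }\Pi v=0 .
\end{equation}

\subsection{A formal diffusion equation}
This subsection only motivates the results. For a function $u(t,x)$, the oscillating part $x^{k-1}f\partial_xu$ of $Yu$ is cancelled by adding $x^{k-2}c\,\partial_xu$ to $u$, where $Xc=-f$. By \eqref{div}, the mean of what remains is $\partial_tu+\Pi(fc)L_0u$ to leading order, with
\[
L_0:=x^{1-d}\partial_x\,x^{d+1-m}\partial_x .
\]
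Averaging over one period suggests that $x$ is a diffusion with generator $L=DL_0$, for a constant $D$. In the variable $Z=x^m$,
\begin{equation}\label{bessel}
L=D\,(m^2Z\partial_Z^2+md\,\partial_Z).
\end{equation}
Up to a scale factor this generates a squared Bessel process of dimension $2d/m$, which is transient exactly when $d>m$.

\section{Data for the Hamiltonian Model and the Main Results}\label{results}

\subsection{The diffusion coefficient}
Let $\phi^t_\tau$ be the unit speed geodesic flow of $g_t$, and define
\begin{equation}\label{D}
\sigma(t):=\lim_{\lambda\downarrow0}\int_0^\infty e^{-\lambda\tau}\,\Pi(\psi_t\;\psi_t\circ\phi^t_\tau)\,d\tau,\qquad
D:=\int_0^1\ell_t^m\sigma(t)\,dt,\qquad L:=DL_0,
\end{equation}
where $\Pi$ is taken at $\varepsilon=0$. By Lemma \ref{poisson} the limit exists and is smooth in $t$. It is non-negative, and it vanishes exactly when $\psi_t$ is the derivative of a smooth function along the geodesic flow, see Ref. \cite{guillarmou}.

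In negative curvature, a symmetric tensor that integrates to zero over all closed geodesics is a symmetrized covariant derivative \cite{CS}. The condition $D>0$ then has the following meaning:
\begin{itemize}
\item for $k=0$, the potential is not of the form $V'(q)+V''(t)$;
\item for $k=1$, the form $\partial_tA_t$ is not exact for some $t$;
\item for $k=2$, for some $t$ the tensor $\partial_tg_t$ is not the sum of a constant multiple of $g_t$ and a Lie derivative of $g_t$.
\end{itemize}

\subsection{The main results}

\begin{theorem}\label{thm}
Assume that the geodesic flow of every $g_t$ is Anosov, that $D>0$ and that $d>m$.
\begin{itemize}
\item[(i)] For every $\delta>0$,
\[
\mu\big(\{|p|\le R\}\setminus\mathcal E\big)=\mathcal O(R^{m+\delta})\quad\mbox{as }R\to\infty.
\]
Since $\mu\{|p|\le R\}$ is of order $R^d$, the set $\mathcal E$ has infinite measure and full density at infinity.
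\item[(ii)] For almost every $z\in\mathcal E$ we have $\log|p(t)|/\log t\to1/m$ as $t\to\infty$.
\item[(iii)] Let $z$ be distributed according to any probability measure $\nu\ll\mu$ with $\nu(\mathcal E)=1$. Then
\[
\frac{(\ell_t|p(t)|_{g_t})^m}{m^2D\,t}
\]
converges in law, as $t\to\infty$, to the gamma distribution with density $Z^{d/m-1}e^{-Z}/\Gamma(d/m)$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{rec_thm}
Assume that the geodesic flow of every $g_t$ is Anosov and that $d\le m$. Then $\mu(\mathcal E)=0$, and almost every point is recurrent for the time-one map of \eqref{ham}.
\end{theorem}

\begin{remark}
For $m=1$, the law in (iii) is the exponential velocity distribution predicted in Ref. \cite{JS}. Theorem \ref{rec_thm} includes the critical dimensions $d=m$. It does not assert that typical recurrent orbits are unbounded. Billiards, and geodesic flows that are not Anosov, such as those on a torus, are outside the scope of this work.
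\end{remark}

\section{Error Estimates}\label{estimates}

\subsection{The Dynamics with Absorption}
Integrals written without a measure are with respect to $d\mu\,dt$, and $y=(t,\log x)$ denotes the slow variables. For a large $b_0$, and for $t_*\ge1$ and $0\le\gamma<1/m$, define the barrier
\[
b(t):=b_0(1+t^2/t_*^2)^{\gamma/2},\qquad r:=x/b(t).
\]
Given $\Lambda\ge1$, the absorption rate is $\kappa=\infty$ for $r\le1$ and
\[
\kappa:=\Lambda x^{-m}\chi_0(r)+x\chi_\infty(r)\quad\mbox{for }r>1.
\]
The functions $\chi_0,\chi_\infty\ge0$ are smooth and fixed. We take $\chi_0=1$ for $r\le3$ and $\chi_0=0$ for $r\ge4$, while $\chi_\infty=(r-1)^{-2}$ near $r=1$ and $\chi_\infty=0$ for $r\ge3/2$.

Two kinds of bounded densities will be used:
\begin{align}
\rho(t,z_t)&=\int_{-\infty}^tF(t',z_{t'})\exp\Big(-\int_{t'}^t\kappa(t'',z_{t''})\,dt''\Big)dt',\label{rho_a}\\
\rho(t,z_t)&=\exp\Big(-\int_{-\infty}^t\kappa(t',z_{t'})\,dt'\Big),\qquad F:=0.\label{rho_b}
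\end{align}
In \eqref{rho_a} the source $F\ge0$ is smooth, with compact support in $\{t_0<t<t_0+1,\ r\ge5\}$ for an integer $t_0\ge4$. The integral of $\kappa$ diverges when an orbit reaches $r=1$. Hence $\rho$ is absolutely continuous along orbits, with $\dot\rho=F-\kappa\rho$, where $\kappa\rho:=0$ if $\rho=0$. By Liouville's theorem,
\begin{equation}\label{weak}
\int\big(\rho\,(Y-\kappa)U+FU\big)=0
\end{equation}
for all smooth $U$ with compact support.

The next lemma replaces $Y$ in \eqref{weak} by the Kolmogorov operator $\partial_t+L$. Let $B$ be the set of points whose $y$ lies within distance one of the $y$-projection of $\operatorname{supp}F$.

\begin{lemma}\label{main_lemma}
For every $N$ there are $n$ and $R_0$ such that the following holds for $b_0\ge R_0$. Let $u(t,x)$ be smooth, with compact support in $(1,\infty)\times[0,\infty)$, and independent of $x$ for $r\le2$. Put
\[
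[u]:=\sum_{i+j\le n}|\partial_t^i(x\partial_x)^{j+1}u| .
\]
Then
\begin{equation}\label{residual}
\begin{split}
\Big|\int\big(\rho\,(\partial_t+L-\kappa)u+Fu\big)\Big|
&\le C\int\rho\,x^{-m}\big(x^{-1}[u]+[\partial_tu]\big)\\
&\quad+C\int_Bx^{-1}[u]+C\sup\, t^2x^{-N}[u].
\end{split}
\end{equation}
The constant $C$ depends on $H,N,\Lambda$ and on bounds for finitely many derivatives of $F$ in $(y,\theta)$. It does not depend on $u,b_0,t_*$ or $t_0$.
\end{lemma}

The lemma is proved in Section \ref{main_proof}. For the density \eqref{rho_a} it extends to functions $u$ on $t\ge t_0-2$ for which $u$ and all $\partial_t^i(x\partial_x)^ju$ are $\mathcal O(t^{-2})$. To see this, cut $u$ off in $t_0-2<t<t_0-1$, at large $t$ and at large $x$. Then remove the cut-off in $x$ and afterwards the one at large $t$. Dominated convergence applies, because $\int\kappa\rho$ and the mass of $\rho$ at each time are at most $\int F$.

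To construct test functions, we use $\tilde x:=b\,\tilde r(r)$, where $\tilde r$ is a smooth positive function that is constant for $r\le2$ and equals $r$ for $r\ge3$. Then $\tilde x$ is comparable to $x$ for $r>1$. The derivatives $\partial_t^i(x\partial_x)^j\log\tilde x$ with $i+j\ge1$ are $\mathcal O(t^{-i})$, uniformly in $b_0$ and $t_*$.

\subsection{Proof of Theorem \ref{thm}}
Fix a smooth $\chi_1\ge0$ with support in $(0,1)$ and integral one.

{\it The absorbed mass.} Fix $0<a<d-m$, $0<\gamma<1/m$ and $K>m$. Let $R$ be a large power of two and take
\[
t_0=R^m,\quad t_*=R^K,\quad R^{1/K}\le b_0\le e^{-C_*}R/20,\quad F=\chi_1(t-t_0)\chi_2(x/R).
\]
Here $\chi_2\ge0$ is smooth, equals one on $[e^{-C_*},2e^{C_*}]$ and has support in $[e^{-C_*}/2,4e^{C_*}]$. Then $r\ge5$ on the support of $F$, and $\int F\le CR^d$. We claim that, for a suitable $\Lambda$, the density \eqref{rho_a} satisfies
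\begin{equation}\label{absorbed}
\int_{t\ge t_1}\kappa\rho\le CR^d\big(b_0t_1^{-1/m}\big)^a\quad\mbox{for }t_0\le t_1\le t_* .
\end{equation}

For any $t_1\ge t_0$, apply \eqref{residual} to
\[
u=\omega(t)\,\tilde x^{-a},\qquad \omega(t)=(t/t_1)^{1+a/m}(1+t/t_1)^{-3-a/m}.
\]
We have $[u]\le Cu$ and $|\partial_tu|+[\partial_tu]\le Cu/t$. For $r\ge3$,
\[
Lu=-c_1x^{-m}u,\qquad c_1:=Da(d-m-a)>0.
\]
For $1<r\le3$ we have $|Lu|\le Cx^{-m}u$ and $\kappa\ge\Lambda x^{-m}$. We can therefore fix $\Lambda$ so that $(L-\kappa/2)u\le-c_1x^{-m}u$ for all $r>1$.

On the support of $\rho$, both $x\ge b_0$ and $t\ge t_0$ are large. So for large $R$ the first error term in \eqref{residual} is at most $\frac{c_1}2\int\rho x^{-m}u$, and
\[
\frac12\int\kappa\rho u\le\int\rho\Big(\frac Ct-\frac{c_1}2x^{-m}\Big)u+C\int_Bu+C\sup_{r\ge2}t^2x^{-N}u .
\]
The three terms on the right are estimated as follows.
\begin{itemize}
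\item The bracket is positive only where $x^m\ge t/C$. The first term is thus at most $CR^d\int_0^\infty\omega\,t^{-1-a/m}dt\le CR^dt_1^{-a/m}$.
\item The second term is at most $CR^{d-a}(t_0/t_1)^{a/m}=CR^dt_1^{-a/m}$.
\item We have $b(t)\ge t^{\min(\gamma,K^{-2})}$. If $N$ is large, depending on $a,\gamma,K$, the third term is at most $Ct_1^{-1-a/m}$.
\end{itemize}
Since $\kappa$ vanishes for $r\ge4$, it follows that
\[
\int_{t_1\le t\le2t_1}\kappa\rho\le CR^d\,b(t_1)^a\,t_1^{-a/m}.
\]
Replace $t_1$ by $2^jt_1$ and sum over $j\ge0$, using $b(2^jt_1)\le2^{j\gamma}b(t_1)$ and $\gamma<1/m$. This proves \eqref{absorbed}.

{\it The measure of $\mathcal E$.} Take $b_0=R^{1/K}$. By periodicity we may start the orbits at the integer time $t_0$. By \eqref{speed}, an orbit that starts with $R\le x\le2R$ carries the weight $\rho=1$ at time $t_0+1$. If it is not accelerated, it later reaches $r=1$, because $b(t)\to\infty$, and then its whole weight has been absorbed. So \eqref{absorbed} with $t_1=t_0$ gives
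\[
\mu\big(\{R\le x\le2R\}\setminus\mathcal E\big)\le CR^{d-a+a/K}.
\]
Taking $a$ close to $d-m$ and $K$ large, and summing over $R$, we obtain (i).

{\it The lower bound on the speed.} Write $x(t)=x(t,z_t)$. Fix $0<\gamma<1/m$, and let $\mathcal N$ be the set of $z\in\mathcal E$ with $\liminf x(t)/t^\gamma=0$. It is invariant under the time-one map. Define the last passage sets
\[
\mathcal N_R:=\{z\in\mathcal N:\ x(0)\le R<x(j)\mbox{ for all integers }j\ge1\}.
\]
For $R'\ge R$, send $z\in\mathcal N_R$ to $z_j$, where $j$ is the last integer with $x(j)\le R'$. This maps $\mathcal N_R$ into $\mathcal N_{R'}$. The map is injective, since an orbit meets $\mathcal N_R$ at most once. It preserves $\mu$, since it is piecewise an iterate of the time-one map. Hence $\mu(\mathcal N_R)$ is non-decreasing in $R$.

Now take $b_0=e^{-C_*}R/20$, and start a point of $\mathcal N_R$ at time $t_0$. By \eqref{speed} it receives the weight one and satisfies $x\ge e^{-C_*}R$ at all later times. Thus $r>4$ until time $t_*$, and nothing is absorbed before then. By the definition of $\mathcal N$, the orbit reaches $r=1$ afterwards. So \eqref{absorbed} with $t_1=t_*$ gives
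\[
\mu(\mathcal N_R)\le CR^{d+a-aK/m},
\]
which tends to zero if $K$ is large. By monotonicity $\mu(\mathcal N_R)=0$ for every $R$. Each orbit in $\mathcal N$ meets some $\mathcal N_R$, with $R$ a power of two, so $\mu(\mathcal N)=0$. We conclude that
\begin{equation}\label{lower}
\liminf_{t\to\infty}\log x(t)/\log t\ge1/m\quad\mbox{for a.e. }z\in\mathcal E.
\end{equation}

{\it General initial data.} From now on let $\gamma=1/(2m)$, $t_*=1$, $\Lambda=1$ and $b_0=R_0$, where $R_0$ corresponds to the value of $N$ used below. By \eqref{lower}, the sets
\[
\mathcal E(t_0):=\{z:\ x(t)\ge6b(t)\mbox{ for all }t\ge t_0\}
\]
increase to $\mathcal E$ as $t_0\to\infty$, up to a null set. For $0\le\rho_0\in C_c^\infty(T^*\Sigma)$, use the source
\[
F(t,z_t)=\chi_1(t-t_0)\chi_3(r)\rho_0(z),
\]
where $\chi_3$ increases smoothly from zero for $r\le5$ to one for $r\ge6$. For $t\ge t_0+1$, the weight $\rho(t,z_t)$ decreases to a limit $\rho_\infty(z)$, and
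\begin{equation}\label{rho_inf}
0\le\rho_\infty\le\rho_0,\qquad\rho_\infty=\rho_0\mbox{ on }\mathcal E(t_0),\qquad
\int\rho_\infty\,d\mu=\int F-\int\kappa\rho .
\end{equation}
Constants may now depend on $\rho_0$, $t_0$ and $b_0$.

{\it The upper bound on the speed.} For an integer $l\ge m$ and $M\ge1$, apply \eqref{residual} with $N=l$ to
\[
u=t^{-1-l/m}\,\frac{\tilde x^l}{1+(\tilde x/M)^l}.
\]
Uniformly in $M$, the last two error terms and $\int Fu$ are bounded, and
\[
|Lu|+Cx^{-m}\big(x^{-1}[u]+[\partial_tu]\big)\le C'x^{-m}u.
\]
Choose $C_1\ge C'$ so large that $x^m\ge C_1t$ implies $r\ge3$. In the region $x^m\ge C_1t$ we have $\partial_tu\le-2u/t$, and so $\partial_tu+C'x^{-m}u\le-u/t$. In the region $x^m\le C_1t$, $r>1$, the terms $\partial_tu$, $x^{-m}u$ and $u/t$ are all $\mathcal O(t^{-2})$. Since $\kappa u\ge0$, we obtain $\int\rho u/t\le C$. Letting $M\to\infty$ gives
\[
\int\rho\,x^l\,t^{-2-l/m}<\infty .
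\]
Together with \eqref{speed}, this shows that $x(t)=\mathcal O(t^{1/m+2/l})$ for almost every $z\in\mathcal E(t_0)$ with $\rho_0(z)>0$. Since $\rho_0$, $t_0$ and $l$ are arbitrary, this bound and \eqref{lower} prove (ii).

{\it The limit law.} Fix $\lambda>0$ and let $t_1\to\infty$. By \eqref{bessel}, the Kolmogorov equation $(\partial_t+L)\bar u=0$ with final value $e^{-\lambda x^m/t_1}$ at time $t_1$ has the solution
\[
\bar u(t,x)=J_t^{-d/m}\exp\Big(-\frac{\lambda x^m}{t_1J_t}\Big),\qquad J_t:=1+\lambda m^2D(1-t/t_1).
\]
Fix $0<\delta<1$, and let $\chi$ decrease smoothly from one on $(-\infty,-\delta]$ to zero on $[0,\infty)$. Apply \eqref{residual} with $N=5m$ to $u=\chi(t-t_1)\bar u(t,\tilde x)$. We have
\[
[u]\le C\frac{x^m}{t_1},\qquad[\partial_tu]\le C\frac{x^m}{t_1}\big(t^{-1}+1_{[t_1-1,t_1]}(t)\big).
\]
These functions vanish unless $t\le t_1$ and $x\ge t^{1/(2m)}$. Hence all three error terms tend to zero.

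The residual $(\partial_t+L)\big(\bar u(t,\tilde x)\big)$ vanishes for $r\ge3$ and is $\mathcal O(1/t_1)$ for $r\le3$. Its contribution also tends to zero, because
\[
\int_{t\le t_1,\ r\le3}\rho\le\big(3b(t_1)\big)^m\int\kappa\rho=\mathcal O(t_1^{1/2}).
\]
Finally, $u$ converges pointwise and boundedly to $\Psi:=(1+\lambda m^2D)^{-d/m}$. By \eqref{rho_inf}, what is left of \eqref{residual} is
\[
-\int\chi'(t-t_1)\,\rho\,\bar u(t,\tilde x)\to\Psi\int\rho_\infty\,d\mu .
\]
For $t_1-\delta\le t\le t_1$, the bound \eqref{speed} shows that
\[
\bar u(t,\tilde x(t))=e^{-\lambda x(t_1)^m/t_1}+\mathcal O(\delta)+o(1)
\]
along every orbit with $\rho>0$. Since $\delta$ is arbitrary,
\[
\int\rho_\infty(z)\,e^{-\lambda x(t_1)^m/t_1}\,d\mu(z)\to\Psi\int\rho_\infty\,d\mu .
\]
Moreover, \eqref{rho_inf} implies
\[
\|\rho_\infty-d\nu/d\mu\|_{L^1}\le2\|\rho_0-d\nu/d\mu\|_{L^1}+\nu\big(\mathcal E\setminus\mathcal E(t_0)\big),
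\]
which can be made arbitrarily small. So the Laplace transform of $x(t)^m/t$ under $\nu$ converges to $\Psi$, and (iii) follows. \qed

\subsection{Proof of Theorem \ref{rec_thm}}
Let $N=2d+2$, $\gamma=0$, $\Lambda=1$ and $b_0\ge R_0$. Use the density \eqref{rho_b}, which is periodic in $t$ and bounded by one. For large $R$, put $t_1=R^{2d+1}$ and
\[
u=t_1^{-1}\chi_1(t/t_1-1)\,\chi(\log x/\log R),
\]
where $\chi$ is smooth, equal to one on $(-\infty,1]$ and equal to zero on $[2,\infty)$. Then
\[
L\,\chi\Big(\frac{\log x}{\log R}\Big)=Dx^{-m}\Big(\frac{\chi''}{\log^2R}+(d-m)\frac{\chi'}{\log R}\Big).
\]
Consequently $\int|Lu|$ is $\mathcal O(1/\log R)$ if $d=m$, and $\mathcal O(R^{d-m})$ if $d<m$. The integral $\int|\partial_tu|$ and the right hand side of \eqref{residual} are $\mathcal O(1/R)$. Therefore $\int\kappa\rho u\to0$ as $R\to\infty$.

By periodicity, the same integral converges to $\int_0^1\!\int\kappa\rho\,d\mu\,dt$. So $\kappa\rho=0$ almost everywhere. Consider an orbit with $x(0)<3b_0$ and $x(t)\to\infty$ as $t\to-\infty$. It has $\kappa\rho>0$ on an interval around the first time at which $x=3b_0$. Such orbits thus form a null set. Letting $b_0\to\infty$, we find that almost no orbit is accelerated backward in time.

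The Hamiltonian $H(-t,q,-p)$ satisfies the same assumptions, so $\mu(\mathcal E)=0$. By Hopf's theorem \cite{hopf}, almost every orbit of the time-one map is either recurrent or tends to infinity. By \eqref{speed}, the second alternative means $z\in\mathcal E$. \qed

\subsection{Regularity of the Density}
We use the pseudodifferential calculus of Ref. \cite[Section 18.1]{hormander}. A {\it cut-off} is an operator $P$ of order zero, with compactly supported kernel, whose principal symbol has modulus at most one. We say that $P=1$ on a cone if $\WF(1-P)$ does not meet that cone.

\begin{lemma}\label{egorov}
Let $\Phi$ be a diffeomorphism, let $P,P'$ be cut-offs and let $s\in\rset$. Assume that for each $\xi\in\WF(P)$, the covector $\xi'=(d\Phi)^{-\top}\xi$ lies where $P'=1$ and satisfies $(|\xi|/|\xi'|)^s\le\delta$. Then, for every $M$,
\[
\|P(v\circ\Phi)\|_{H^s}\le C_0\delta\|P'v\|_{H^s}+C\|v\|_{H^{-M}} .
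\]
The last norm is taken over a compact set, and $C_0$ depends only on a bound for the Jacobian of $\Phi^{-1}$. The estimate is uniform under perturbations of $\Phi$ that are small in $C^1$ and bounded in $C^\infty$.
\end{lemma}

\begin{proof}
Let $I_s=(1-\Delta)^{s/2}$. By the change of variables formula, $I_sP(v\circ\Phi)=(QI_sv)\circ\Phi$. Here $Q$ has order zero, its principal symbol is bounded by $\delta$, and $QI_s(1-P')$ is smoothing. G\aa rding's inequality gives $\|Qw\|_{L^2}\le2\delta\|w\|_{L^2}+C\|w\|_{H^{-M-|s|}}$, which we apply to $w=I_sP'v$. The constants involve finitely many derivatives of the data, and the hypotheses, with $2\delta$ in place of $\delta$, persist under $C^1$-small perturbations.
\end{proof}

Let $TS=\rset X\oplus E^\st\oplus E^\un$ be the Anosov splitting, which is continuous in $(\pi,\theta)$. Let $E^*$ be the annihilator of $\rset X\oplus E^\st$, and define the cones
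\[
\Gamma^\un_\alpha:=\{\xi:\ |\xi_{|E^\un}|\ge\alpha|\xi|\},\qquad
\Gamma^\st_\alpha:=\{\xi:\ |\xi_{|E^\st}|\ge\alpha|\xi|\}.
\]
Decreasing $\varepsilon_0$ if necessary, fix $\alpha>0$ such that $E^*\subset\Gamma^\un_{8\alpha}$ for all $\pi$.

The map $(d\varphi_T)^\top$ expands the restriction of a covector to $E^\un$ exponentially, and keeps its restriction to $\rset X\oplus E^\st$ bounded. For large $T$ it therefore maps any given $\Gamma^\un_{\alpha'}$ into $\Gamma^\un_{7\alpha}$, with an arbitrarily large expansion. The Jacobian of $\varphi_T$ is bounded uniformly in $T$, because $\mu_\pi$ is invariant.

Let $\alpha'$ be small, and let $P$ be a cut-off with $\WF(P)\subset\Gamma^\un_{\alpha'}$ and $P=1$ on $\Gamma^\un_{2\alpha'}$. For $s>0$ and large $T$, Lemma \ref{egorov} gives
\begin{equation}\label{contract}
\|P(v\circ\varphi_{-T})\|_{H^s}\le\tfrac12\|Pv\|_{H^s}+C\|v\|_{H^{-M}} .
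\end{equation}
By iteration,
\begin{equation}\label{iterate}
\sup_{\tau\ge0}\|P(v\circ\varphi_{-\tau})\|_{H^s}<\infty\quad\mbox{for }v\in C^\infty(S).
\end{equation}
Both bounds also hold with $\Gamma^\st$ in place of $\Gamma^\un$ and the direction of time reversed.

We now carry this argument over to the full flow. The {\it chart} with centre $y_c=(t_c,\log x_c)$ has the coordinates $(\zeta,\theta)\in\rset^2\times S$, where
\[
\zeta=x_c^{1/2}(y-y_c).
\]
In this chart we use the cones of the parameter $(t_c,0)$, and a cut-off $G$ on $S$ with $\WF(G)\subset\Gamma^\un_{5\alpha}$ and $G=1$ on $\Gamma^\un_{6\alpha}$. Define
\[
\|v\|_{s,G}:=\|v\|_{H^{-s}(S)}+\|(1-G)v\|_{L^2(S)}.
\]
By compactness of $\rset/\mathbb Z$, the operator $G$ and the cut-offs in the next proof can be taken from finite families.

\begin{lemma}\label{pairing}
For every even $s\ge2$ there is $R_0$ such that the following holds for $b_0\ge R_0$. In every chart, and for every smooth $w$ supported in $|\zeta|\le1/2$, the densities \eqref{rho_a} and \eqref{rho_b} satisfy
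\[
\Big|\int\rho\,w\,d\zeta\,d\theta\Big|\le C\max_{|\beta|\le s}\sup_\zeta\|\partial_\zeta^\beta w\|_{s,G}.
\]
The constant is uniform in the chart, and in the sense of Lemma \ref{main_lemma}.
\end{lemma}

\begin{proof}
{\it A recursion for $\rho$.} Let $\Phi_\tau$ be the flow of $Y/x$, and fix $T\ge1$. By \eqref{Y}, on $|\zeta|\le5$ the map $\Phi_{-T}$ differs from $\mathrm{Id}\times\varphi_{-T}$ by $\mathcal O(x_c^{-1/2})$ in every $C^j$ norm, where $\varphi$ has the parameter $(t_c,0)$. Put
\[
\mathcal K_T=\exp\Big(-\int_0^T(\kappa/x)\circ\Phi_{-\tau}\,d\tau\Big),\qquad F_T=\int_0^T(F/x)\circ\Phi_{-\tau}\,d\tau .
\]
If $R_0$ is large, no absorption occurs within time $T$ of the support of $F$. Then $\rho$ is the bounded pointwise limit of the iterates
\[
\rho^{(i+1)}=\mathcal K_T\;\rho^{(i)}\circ\Phi_{-T}+F_T ,
\]
with $\rho^{(0)}=0$ for \eqref{rho_a} and $\rho^{(0)}=1$ for \eqref{rho_b}.

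All derivatives of $F_T$ and $\mathcal K_T$ are bounded uniformly in the charts. For $\mathcal K_T$, this needs checking only when the minimum $\delta$ of $r-1$ on the orbit segment is small and positive. Since $r$ is Lipschitz along the segment, the integral in the exponent is then at least $1/(C\delta)$, while its derivatives of order $j$ are $\mathcal O(\delta^{-2-j})$.

{\it The contraction.} Let $(\eta,\xi)$ be dual to $(\zeta,\theta)$, and let
\[
\hat\Gamma_\alpha=\{(\eta,\xi):\ |\xi_{|E^\un}|\ge\alpha|(\eta,\xi)|\}.
\]
Choose cut-offs $P$ and $P'$ as follows:
\begin{itemize}
\item $P$ is supported in $|\zeta|\le2$, has $\WF(P)\subset\hat\Gamma_\alpha$, and equals one on $\hat\Gamma_{2\alpha}$ over $|\zeta|\le1$;
\item $P'$ is supported in $|\zeta|\le4$, has $\WF(P')\subset\hat\Gamma_{3\alpha}$, and equals one on $\hat\Gamma_{4\alpha}$ over $|\zeta|\le3$.
\end{itemize}
Let $\mathcal R(v)$ be the supremum of $\|Pv\|_{H^s}$ over all charts with $x_c\ge b_0/2$. Only the charts that meet $r\ge1$ contribute to $\mathcal R(\rho^{(i+1)})$.

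In such a chart, the disc $|\zeta|\le4$ is covered by a bounded number of unit discs of neighbouring charts. For large $R_0$ the transition maps are almost isometries, and the cones of these charts almost coincide. A partition of unity then gives
\[
\|P'v\|_{H^s}\le C_1\mathcal R(v)+C\|v\|_{L^\infty},
\]
with $C_1$ independent of $T$.

For large $T$, the transposed derivative of $\mathrm{Id}\times\varphi_T$ maps $\hat\Gamma_\alpha$ into $\hat\Gamma_{5\alpha}$, with an arbitrarily large expansion. Choose first $T$ and then $R_0$ large, and apply Lemma \ref{egorov} to $\Phi_{-T}$, $P\mathcal K_T$ and $P'$. This yields
\[
\mathcal R(\rho^{(i+1)})\le\tfrac12\mathcal R(\rho^{(i)})+C,
\]
and hence $\mathcal R(\rho)\le C$.

{\it The pairing.} The part $(1-G)w$ is controlled because $\rho$ is bounded. For $v=Gw$, write
\[
\langle\rho,v\rangle=\langle P\rho,v\rangle+\langle\rho,(1-P^*)v\rangle .
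\]
The first term is at most $\mathcal R(\rho)\|v\|_{H^{-s}}$. For the second term we bound $(1-P^*)v$ in $L^2$. By pseudolocality it suffices to do so over $|\zeta|\le1$, in two conic regions.

Where $|\eta|\ge|\xi|/2$, the operator $\Delta_\zeta^{s/2}$ is elliptic, which gives the bound $C\|\Delta_\zeta^{s/2}v\|_{H^{-s}}+C\|v\|_{H^{-s}}$. Where $|\eta|\le|\xi|$, a point of $\WF(1-P^*)$ has $|\xi_{|E^\un}|<3\alpha|\xi|$, so $\xi\notin\WF(G)$. The composition of this part of $1-P^*$ with $G$ is then smoothing, by Ref. \cite[Theorem 18.1.35]{hormander}.
\end{proof}

\subsection{The Correctors}
Let $\mathcal D$ be the class of families $\pi\mapsto c(\pi)$ of distributions on $S$ with the following two properties:
\begin{itemize}
\item for each $j$, locally in $\pi$, the family is $C^j$ with values in some $H^{-s}$;
\item if a cut-off $Q$ satisfies $\WF(Q)\cap E^*(\pi)=\emptyset$ for all $\pi$ in an open set $O$, then $Qc$ is smooth on $O\times S$.
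\end{itemize}
Differential operators in $(\pi,\theta)$ with smooth coefficients preserve $\mathcal D$, and $\Pi$ maps $\mathcal D$ to smooth functions of $\pi$. The next lemma is a form of the resolvent theory in Refs. \cite{FS,DZ,bonthonneau}. We prove the version that we need.

\begin{lemma}\label{poisson}
If $h\in\mathcal D$ and $\Pi h=0$, there is a unique $c\in\mathcal D$ with $Xc=h$ and $\Pi c=0$. If $h$ is smooth, then $c=-\lim_{\lambda\downarrow0}\int_0^\infty e^{-\lambda\tau}h\circ\varphi_\tau\,d\tau$ in the sense of distributions.
\end{lemma}

\begin{proof}
Fix $\pi_0$ and $s,l\ge1$. Call a cut-off $Q$ admissible if $\WF(Q)\cap E^*(\pi_0)=\emptyset$, and put $\|v\|_Q=\|v\|_{H^{-s}}+\|Qv\|_{H^l}$. We claim that for each admissible $Q$ there is an admissible $Q'$ such that
\begin{equation}\label{apriori}
\|v\|_Q\le C\big(\|(X_\pi-\lambda)v\|_{Q'}+|\Pi_\pi v|\big)
\end{equation}
for $\pi$ near $\pi_0$, small $\lambda\ge0$, and all $v$ with $\|v\|_{Q'}<\infty$.

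{\it The estimate with a compact remainder.} With $h=(X_\pi-\lambda)v$ we have
\begin{equation}\label{duhamel}
v=e^{-\lambda T}v\circ\varphi_T-\int_0^Te^{-\lambda\tau}h\circ\varphi_\tau\,d\tau .
\end{equation}
The cone $\WF(Q)$ is covered by the set $\xi(X_{\pi_0})\ne0$ and the interior of some $\Gamma^\st_{2\alpha'}$. On the first set $X_\pi-\lambda$ is elliptic, for $\pi$ near $\pi_0$. On the second we use \eqref{duhamel} and the time-reversed form of \eqref{contract}. The images of $\Gamma^\st_{\alpha'}$ under the flow, for $0\le\tau\le T$, stay away from $E^*(\pi_0)$, so we can take $Q'=1$ on them and on $\WF(Q)$. After absorbing the term with the factor $1/2$, we obtain
\[
\|Qv\|_{H^l}\le C\|h\|_{Q'}+C\|v\|_{H^{-s-1}} .
\]
On $E^*(\pi_0)$ the map $(d\varphi_T)^{-\top}$ contracts exponentially. Choose $T$ large, and then a cut-off $P$ that equals one on $E^*(\pi_0)$ and has a sufficiently narrow wave front set. Lemma \ref{egorov}, with the index $-s$, gives
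\[
\|P(v\circ\varphi_T)\|_{H^{-s}}\le\tfrac12\|v\|_{H^{-s}}+C\|v\|_{H^{-s-1}}.
\]
Insert this in \eqref{duhamel}, and apply the previous bound to the admissible operator $1-P$. After enlarging $Q'$, this proves \eqref{apriori} with $\|v\|_{H^{-s-1}}$ in place of $|\Pi_\pi v|$.

{\it Removal of the remainder.} Let $G$ be a cut-off with $\WF(G)\subset\Gamma^\un_{5\alpha}$ and $G=1$ on $E^*(\pi_0)$. We may assume that $Q=1$ on $\WF(1-G)$. Suppose that \eqref{apriori} fails along a sequence with $(\pi,\lambda)\to(\pi_0,0)$. The compact embedding $H^{-s}\subset H^{-s-1}$ then produces $v\ne0$ with
\[
\|v\|_Q\le1,\qquad Xv=0,\qquad\Pi v=0
\]
at the parameter $\pi_0$.

For smooth $w$, let $w_T=T^{-1}\int_0^Tw\circ\varphi_{-\tau}\,d\tau$, so that $\Pi(vw)=\Pi(vw_T)$. By ergodicity $w_T\to\Pi w$ in $L^2$. By \eqref{iterate}, $G^*w_T$ is bounded in $H^s$, and so it converges weakly there. Since $v\in H^{-s}$ and $(1-G)v\in L^2$, we get $\Pi(vw)=\Pi v\,\Pi w=0$. This contradicts $v\ne0$ and proves \eqref{apriori}.

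{\it Existence at $\pi_0$.} For smooth $h$, the function $v_\lambda=-\int_0^\infty e^{-\lambda\tau}h\circ\varphi_\tau\,d\tau$ lies in $L^2$, has mean zero and solves $(X-\lambda)v_\lambda=h$. All its norms $\|v_\lambda\|_{Q'}$ are finite, by ellipticity and the time-reversed form of \eqref{iterate}. By \eqref{apriori}, $v_\lambda$ is bounded as $\lambda\to0$. Each limit point solves the problem and has wave front set in $E^*$. Such a solution is unique, by \eqref{apriori} with $\lambda=0$.

A general $h\in H^{-s}$ with $\WF(h)\subset E^*$ is the limit of its mollifications in all the norms $\|\cdot\|_{Q'}$. We subtract their means. The corresponding solutions form a Cauchy sequence, again by \eqref{apriori}.

{\it Dependence on $\pi$.} By \eqref{apriori}, $c(\pi)$ is bounded near $\pi_0$ in each norm $\|\cdot\|_Q$. The difference $v=c(\pi')-c(\pi)$ satisfies
\[
X_{\pi'}v=h(\pi')-h(\pi)-(X_{\pi'}-X_\pi)c(\pi),\qquad\Pi_{\pi'}v=(\Pi_\pi-\Pi_{\pi'})c(\pi).
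\]
Thus $c$ is Lipschitz when $s$ is increased by one.

Let $\partial$ be a partial derivative in $\pi$. After division by the increment, the first right hand side converges to $h_1=\partial h-(\partial X)c$, which therefore has mean zero. Let $c_1$ solve $Xc_1=h_1$ with $\Pi c_1=-(\partial\Pi)c$. Apply \eqref{apriori}, with $s$ increased by two, to the difference quotient minus $c_1$. This shows that $\partial c=c_1$. The equation for $c_1$ is of the same type as that for $c$, with a prescribed mean, so induction gives the derivatives of all orders.
\end{proof}

\subsection{Proof of Lemma \ref{main_lemma}}\label{main_proof}
Fix an integer $J>2(N+d+1)$. The number $n$ in the definition of $[u]$ is increased finitely many times below.

{\it The expansion.} Let $u_0=u$, and define $u_1,\dots,u_J$ by
\[
xXu_{j+1}=-(1-\Pi)(W-\kappa)u_j,\qquad\Pi u_{j+1}=0 .
\]
Since $\Pi f=0$, we have $u_1=x^{k-3}c\;x\partial_xu$, where $Xc=-f$. The operator $W=\partial_t-\varepsilon^{2-k}f\,\varepsilon\partial_\varepsilon$ preserves $x^i\mathcal D$ for every $i$, and $X$ commutes with multiplication by functions of $y$. By induction and Lemma \ref{poisson}, each $u_j$ with $j\ge1$ is therefore a finite sum of terms
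\begin{equation}\label{terms}
x^{k-2-j}\;c'(t,1/x,\theta)\;\kappa'(y)\;\partial_y^\beta(x\partial_xu),\qquad |\beta|\le j-1.
\end{equation}
Here $c'\in\mathcal D$ depends only on $H$, and $\kappa'$ is a product of derivatives of $\kappa$, possibly empty or of order zero. These terms are supported in $r\ge2$. All $y$-derivatives of $\kappa$ are $\mathcal O(x^{-m})$ for $r\ge3/2$.

Put $w=u_1+\dots+u_J$. The recursion gives
\[
(Y-\kappa)(u+w)=\tilde Lu+(W-\kappa)u_J,\qquad\tilde Lu:=(\partial_t-\kappa)u+\sum_{j=1}^{J-1}\Pi Wu_j .
\]
By \eqref{div} and \eqref{terms}, we have $\Pi Wu_j=\mathcal O(x^{1-m-j}[u])$ and
\[
\Pi Wu_1=x^{1-d}\partial_x\big(x^{d+1-m}\,\Pi(fc)\,\partial_xu\big).
\]
By \eqref{f}, \eqref{D} and Lemma \ref{poisson}, the smooth function $\Pi(fc)$ equals $D(t):=\ell_t^m\sigma(t)$ at $\varepsilon=0$. Hence, pointwise,
\begin{equation}\label{Ltilde}
\tilde Lu=\big(\partial_t+D(t)L_0-\kappa\big)u+\mathcal O(x^{-m-1}[u]).
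\end{equation}

{\it Smoothing in the slow variables.} The function $w$ loses regularity in $\theta$ with each derivative in $y$, so Lemma \ref{pairing} does not apply to it directly. Choose an even $s$ so large that the derivatives in $\pi$ of order at most $J+1$ of all the coefficients $c'$ lie in $H^{1-s}$, for $|\varepsilon|\le\varepsilon_0/2$. Then choose $R_0$ as in Lemma \ref{pairing}. These derivatives are also uniformly smooth outside a narrow cone around $E^*(t_c,0)$, in each chart, if $R_0$ is large.

Let $\vartheta_i(y)$ be a partition of unity at unit scale, and let $x_i$ be a value of $x$ on the support of $\vartheta_i$. Take a kernel in $C_c^\infty(\rset^2)$ with integral one and vanishing moments of orders $1,\dots,J$. Let $\mathcal M_i$ be convolution in $y$ with this kernel at the scale $x_i^{-1/2}$, and put
\[
w^\flat:=\sum_i\mathcal M_i(\vartheta_iw),\qquad e:=(Y-\kappa)(u+w^\flat)-\tilde Lu .
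\]
Let $[u]^*(y)$ be the supremum of $[u]$ over the unit disc around $y$. Taylor's formula gives
\[
\begin{array}{ll}
\partial_y^\beta(w^\flat-w)=\mathcal O\big(x^{(|\beta|-J-1)/2}[u]^*\big)&\mbox{for }|\beta|\le J+1,\\[3pt]
\partial_y^\beta w^\flat=\mathcal O\big(x^{\max(0,|\beta|-J-1)/2}[u]^*\big)&\mbox{for every }\beta .
\end{array}
\]
Both bounds hold in $H^{1-s}$, and in $H^1$ microlocally outside the narrow cone. We claim that, in each chart,
\begin{equation}\label{e_bound}
\|\partial_\zeta^\beta e\|_{s,G}\le Cx^{1-J/2}[u]^*\quad\mbox{for }|\beta|\le s.
\end{equation}
Recall that $\partial_\zeta=x_c^{-1/2}\partial_y$ and that the coefficients of $Y$ are $\mathcal O(x)$. For $|\beta|\le J$, the claim follows from the first bound, \eqref{terms} and the identity
\[
e=(Y-\kappa)(w^\flat-w)+(W-\kappa)u_J.
\]
For $|\beta|>J$, it follows from the second bound and the identity
\[
e=(Y-\kappa)w^\flat+\big((Y-\kappa)u-\tilde Lu\big),
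\]
since the last bracket is a smooth function whose derivatives of order at most $s$ are $\mathcal O([u])$. The same argument applies after multiplication of $e$ by the smooth density of $\mu_\pi$.

{\it The residual along the flow.} The family $w^\flat$ is smooth in $y$, with compact support in $r>3/2$. Mollify it in $\theta$, insert it in \eqref{weak}, and pass to the limit with Lemma \ref{pairing}. Adding \eqref{weak} for $u$, we obtain
\[
\int(\rho\,\tilde Lu+Fu)=-\int\rho\,e-\int Fw^\flat ,
\]
where the pairing $\int\rho\,e$ is defined by that limit. Since $F$ is smooth and $\|w\|_{H^{-s}}\le Cx^{-1}[u]$, the last term is at most $C\int_Bx^{-1}[u]$ in modulus.

Split $e$ by a partition of unity into pieces supported in the discs $|\zeta|\le1/2$ of charts, with bounded overlap. Lemma \ref{pairing} and \eqref{e_bound} give
\[
\Big|\int\rho\,e\Big|\le C\int x^{d+1-J/2}[u]^*\,dy\le C\sup\,t^2x^{-N}[u],
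\]
by the choice of $J$. Together with \eqref{Ltilde}, this proves \eqref{residual} with $D(t)L_0$ in place of $L$, and without the term $[\partial_tu]$.

{\it Averaging over the period.} Let $\Theta$ be a periodic function with $\Theta'=D-D(t)$. Apply the estimate just proved to $\hat u=u+\Theta L_0u$, which is again independent of $x$ for $r\le2$. We have
\[
\big(\partial_t+D(t)L_0-\kappa\big)\hat u=(\partial_t+L-\kappa)u+\Theta\big(L_0\partial_tu+D(t)L_0^2u-\kappa L_0u\big).
\]
The last bracket is $\mathcal O(x^{-m}[\partial_tu]+x^{-2m}[u])$. Moreover $\hat u-u=\mathcal O(x^{-m}[u])$, and $[\hat u]\le C[u]$ once $n$ is increased by two on the right hand side. Since $m\ge1$, these differences are covered by the error terms in \eqref{residual}. \qed

\end{document}
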